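\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\su}{\mathsf u}
\newcommand{\sw}{\mathsf w}
\newcommand{\sr}{\mathsf r}
\newcommand{\sH}{\mathsf H}
\newcommand{\del}{\partial}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Density of ancient Navier--Stokes solutions]{Density of ancient solutions of the three-dimensional Navier--Stokes equations in a channel with no-slip boundary conditions}
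\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bardos--Tartar problem asks whether the states that a viscous incompressible flow can occupy at a given positive time are dense in the energy space. We prove that they are for the unforced three-dimensional Navier--Stokes equations in a periodic channel with no-slip walls. In fact, every solenoidal field in $W^1_2$ that vanishes on the walls is a $W_2^1$-limit of values of smooth solutions that exist for all negative times. No smallness or symmetry is assumed.

The solutions emanate from unstable shear modes of high frequency. We construct a right inverse of the time-dependent Orr--Sommerfeld operator in exponentially weighted spaces and use it to prescribe the envelope of an unstable wave. The wave leaves a Reynolds stress behind when the shear dies out, and a convexity and saturation argument turns these stresses into arbitrary velocity fields.
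\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Viscosity smooths a flow and wears down its small scales. One may therefore ask what can be said about a velocity field if one knows only that it has evolved freely for some time. For the periodic viscous Burgers equation the answer is a strong constraint, since $u_x\le 1/t$ for every initial datum. For the Stokes system there is no constraint up to closure, since finite sums of eigenfunctions have an infinite past.

We study this question for the Navier--Stokes equations
\begin{equation}\label{NS}
\begin{cases}
\del_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\quad \dv u=0&\text{in }\Omega=\T^2\times(0,2\pi),\\
u=0&\text{on }\del\Omega .
\end{cases}
\end{equation}
Here $\T^2=\R/\ell_1\mathbb Z\times\R/\ell_2\mathbb Z$ with arbitrary periods, and both $u$ and $p$ are periodic. Points are written $(x,y)=(x_1,x_2,y)$, so that $e_3$ is normal to the walls. Other viscosities and widths reduce to \eqref{NS} by scaling.

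In their work on backward uniqueness, Bardos and Tartar \cite{BT} conjectured that the solution operator of the two-dimensional equations has dense range in the energy space. For periodic boundary conditions, Constantin, Foias, Kukavica and Majda \cite{CFKM} proved that solutions defined for all negative times are dense with respect to a weaker norm. Related models are treated in \cite{Vuk,GT}. Recently, Barnes, Liew and Titi \cite{BLT} proved the conjecture in the energy norm for two-dimensional periodic flows with a time-independent force, together with its hyperviscous analogue.

All these density results concern domains without boundary. The argument of \cite{CFKM} rests on the identity $\int(u\cdot\nabla u)\cdot\Delta u=0$, which fails in three dimensions and also fails in the presence of no-slip walls. With no-slip walls, global controllability by a localized force has been obtained in \cite{HLZ}, but there the force acts during the evolution. Here the initial datum is the only freedom.

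The present work solves the density problem for \eqref{NS}, that is, in three dimensions and with no-slip walls. We show in Theorem \ref{thm:main} that the values at $t=0$ of smooth solutions on $(-\infty,0]$ are dense among all solenoidal $W^1_2$-fields that vanish on $\del\Omega$. It is enough to use solutions which approach one of the shear modes $ce^{-N^2t}\sin(Ny)e_1$ as $t\to-\infty$. We use the flatness of the walls and the absence of a force, and we make no claim about general bounded domains.

Our strategy is the following. In the distant past the shear mode has a huge Reynolds number and is unstable. We invert the linearized operator in exponentially weighted spaces, with control of the dependence on $N$, and obtain growing waves with a prescribed envelope. Their growth rate exceeds half of the rate in the energy inequality, so the nonlinear problem can be solved forward from $t=-\infty$. Near $t=0$ shear and wave are both dissipated, and the divergence of their accumulated Reynolds stress remains. Finally, we show that the states obtained in this way generate all others.

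Several ideas are borrowed. The continued fraction for the sinusoidal profile is due to Meshalkin and Sinai \cite{MS}, and the indefinite form in Appendix \ref{app} is Arnold's. We use Squire's transformation \cite{Sq}, the vorticity boundary condition of \cite{An}, and anisotropic norms as in \cite{If}. For the persistence of inviscid instabilities under viscosity and the passage to nonlinear solutions, see \cite{LL,Gr}. The creation of low frequencies by the stress of a decaying oscillation underlies \cite{BP,CP}, and the stress of an unstable mode is used in \cite{HQSZ}. Convexification and saturation are modeled on Agrachev and Sarychev \cite{AS}.

Section \ref{sec:pre} fixes the function spaces and proves two closure properties of the set of approximable states. Section \ref{sec:lin} treats the linearized problem, and its main result is Proposition \ref{prop:wave}. In Section \ref{sec:nonlin} we construct ancient solutions and prove Theorem \ref{thm:main}, from which density of the range follows (Theorem \ref{thm:range}). Appendix \ref{app} contains the spectral analysis of the Rayleigh equation.

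\section{Preliminaries}\label{sec:pre}
\subsection{Regular solutions}
Let $H$ and $\cV$ be the closures in $L_2$ and $W^1_2$ of the solenoidal fields in $C_c^\infty(\Omega)$, and let $\PP$ be the orthogonal projection onto $H$. A \emph{regular solution} on $[0,T]$ is a weak solution of \eqref{NS} in
\[
\mathbb E=L_\infty(0,T;H)\cap L_2(0,T;\cV)\cap L_4(0,T;L_\infty(\Omega)).
\]
This is a Serrin class, and the following facts are classical.

\begin{lemma}[cf.\ \cite{So,Te}]\label{lem:std}
A regular solution is determined by $u(0)$ and is smooth on $(0,T]\times\overline\Omega$. For $t>0$ the norm $\|u(t)\|_{W^2_2}$ is bounded in terms of $t$ and $\|u\|_{\mathbb E}$. If $u(0)\in\cV$, then $u\in C([0,T];\cV)$, all data close to $u(0)$ in $\cV$ have regular solutions on $[0,T]$, and these depend continuously on the data in $C([0,T];\cV)$.
\end{lemma}

Let $\cA$ be the set of values $u(0)$ of smooth solutions on $(-\infty,0]\times\overline\Omega$ such that
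\begin{equation}\label{past}
\|u(t)-ce^{-N^2t}\sin(Ny)e_1\|_{L_2}\to0\quad\text{as }t\to-\infty
\end{equation}
for some $N\in\mathbb N$ and $c>0$. By Lemma \ref{lem:std}, its closure $\overline\cA$ in $\cV$ is forward invariant along regular solutions. Let $\cC$ be the set of $v\in H$ from which a regular solution issues with $u(t)\in\overline\cA$ for $t>0$. Then $\cC$ contains $\overline\cA$ and is forward invariant as well.

\subsection{Families of solutions}
Oscillating solutions will be estimated together with their phase shifts. Consider families $v=(v^\theta)$ of functions on $\Omega$, indexed by $\theta\in\R/2\pi\mathbb Z$. For $\alpha$ in the dual lattice of $\T^2$ put $Z=(\del_\theta,\del_1-\alpha_1\del_\theta,\del_2-\alpha_2\del_\theta)$ and
\[
|v|_\alpha^2(y)=\sum_{|\beta|\le2}\iint|Z^\beta v|^2\,d\theta\,dx,\qquad
\|v\|_\alpha=\big\||v|_\alpha\big\|_{L_2(0,2\pi)},\qquad
\|v\|_{\alpha,\infty}=\sup_y|v|_\alpha .
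\]
In the variables $(\theta+\alpha\cdot x,x)$, the quantity $|\cdot|_\alpha$ is the $W^2_2$-norm on a three-dimensional torus. Hence, uniformly in $\alpha$ and $\theta$,
\begin{equation}\label{alg}
\|vw\|_\alpha\le C\|v\|_{\alpha,\infty}\|w\|_\alpha,\qquad
\|v^\theta\|_{L_2}\le C\|v\|_\alpha,\qquad
\|v^\theta\|_{L_\infty}\le C\|v\|_{\alpha,\infty}.
\end{equation}
Moreover, $\|v\|_{\alpha,\infty}^2\le2\|v\|_\alpha\|\del_yv\|_\alpha$ if $v$ vanishes on $\del\Omega$. The operators $Z$ commute with $\nabla$ and $\PP$. We write $\mathbb X$ for the space of $\theta$-independent $v\in H$ with $\|v\|_0<\infty$.

\begin{lemma}\label{lem:energy}
Let $\bar u=\bar u_1(t,y)e_1$, and let $W$ be a family of solenoidal fields, both smooth and zero on $\del\Omega$. Suppose that $\bar u+W$ solves \eqref{NS} with a right-hand side $f+\dv F$. Let an $H$-valued initial family $z$ with $\|z\|_\alpha<\infty$ be given. Then there is a family of regular solutions $\bar u+W+z$ of \eqref{NS} satisfying the a priori bounds implied by
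\begin{equation}\label{energy}
\begin{aligned}
\tfrac d{dt}\|z\|_\alpha^2+\|\nabla z\|_\alpha^2\le{}&\big(\|\del_y\bar u\|_{L_\infty}+C\|W\|_{\alpha,\infty}^2\big)\|z\|_\alpha^2\\
&+C\|z\|_\alpha^6+2\|f\|_\alpha\|z\|_\alpha+C\|F\|_\alpha^2,
\end{aligned}
\end{equation}
on every time interval on which this inequality bounds $\|z\|_\alpha$.
\end{lemma}
\begin{proof}
We have
\[
\del_tz-\Delta z+\bar u\cdot\nabla z+z_3\del_y\bar u+\dv(W\otimes z+z\otimes W+z\otimes z)+\nabla p=-f-\dv F .
\]
Apply $Z^\beta$ and test with $2Z^\beta z$. Since $\bar u$ depends on neither $\theta$ nor $x$, the transport term drops out. The next term contributes at most $\|\del_y\bar u\|_{L_\infty}\|z\|_\alpha^2$, because $2|z_1z_3|\le|z|^2$. By \eqref{alg}, the quadratic term contributes at most $C\|z\|_\alpha^{3/2}\|\nabla z\|_\alpha^{3/2}$. Young's inequality gives \eqref{energy}. The computation is valid for Galerkin approximations by Stokes eigenfunctions that are Fourier modes in $(\theta,x)$. It bounds each $z^\theta$ in $\mathbb E$, and we may pass to the limit.
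\end{proof}

\begin{lemma}\label{lem:closed}
Let $v_n$ be $H$-valued families with $\sup_n\|v_n\|_{\alpha_n}<\infty$. If $v_n^0\in\cC$ and $v_n^0\wto v$ in $H$, then $v\in\cC$. In particular, $\cC\cap\mathbb X$ is weakly sequentially closed in $\mathbb X$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:energy} with $\bar u=W=0$, the solutions $u_n$ with data $v_n^0$ are bounded in $\mathbb E$ for some fixed $T>0$. By the Aubin--Lions lemma a subsequence converges to a regular solution $u$ with $u(0)=v$. For $t>0$, Lemma \ref{lem:std} gives $u_n(t)\to u(t)$ in $\cV$, so $u(t)\in\overline\cA$.
\end{proof}

\begin{lemma}\label{lem:kick}
Let $v_n$ be $H$-valued families with $\sup_n\|v_n\|_{\alpha_n}<\infty$ and $v_n^0\wto v$. Let $W_n$ be smooth solenoidal families vanishing on $\del\Omega$, and put $f_n=\del_tW_n-\Delta W_n+W_n\cdot\nabla W_n$. Assume that, for some $c>0$,
\[
n\|W_n(t)\|_{\alpha_n,\infty}+\|f_n(t)\|_{\alpha_n}\le Cn^2e^{-cn^2t},\qquad\int_0^\infty f_n^0\,dt\wto J\quad\text{in }L_2 .
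\]
If $v_n^0+W_n^0(0)\in\cC$ for all $n$, then $v-\PP J\in\cC$.
\end{lemma}
\begin{proof}
Let $W_n+z_n$ be the solutions with $z_n(0)=v_n$. For large $n$, \eqref{energy} bounds $\|z_n\|_{\alpha_n}$ uniformly on $[0,1/n]$. Test the equation for $z_n^0$ with a solenoidal field in $C_c^\infty(\Omega)$ and integrate over $[0,1/n]$. All terms except $f_n$ contribute $O(1/n)$, so $z_n^0(1/n)\wto v-\PP J$. Since $\|W_n(1/n)\|_{\alpha_n}\to0$, Lemma \ref{lem:closed} applies.
\end{proof}

\section{The linearized problem}\label{sec:lin}
We work in the rescaled variables
\[
\tau=N^2t,\qquad Y=Ny\in I=(0,2\pi N),\qquad\sigma=e^{-\tau},\qquad s=-\sigma .
\]
The shear is then $\sigma U(Y)e_1$ with $U=\sin Y$, and $\del_\tau=\sigma\del_s$. Put $\Delta_k=\del_Y^2-k^2$. A planar perturbation with stream function $e^{ikX}\psi$ solves the linearized equations if
\begin{equation}\label{OS}
\del_s\omega+ikU(\omega-\psi)-\sigma^{-1}\Delta_k\omega=F,\qquad\omega=-\Delta_k\psi,
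\end{equation}
holds with $F=0$. The no-slip condition reads $\psi=\del_Y\psi=0$ on $\del I$. Throughout, $k$ is close to $k_*=1/\sqrt2$.

\subsection{The Rayleigh equation}
Inviscid solutions $e^{\lambda s}\psi$ satisfy the Hill equation
\begin{equation}\label{Hill}
\sH_\lambda\psi:=-\Delta_k\psi-\frac{ikU}{\lambda+ikU}\,\psi=0 .
\end{equation}
Let $\Theta(\lambda,k)$ be the trace of its monodromy matrix over $[0,2\pi]$. Let $\mathsf s$ be the solution with $\mathsf s(0)=0$ and $\mathsf s'(0)=1$. Both are holomorphic in $(\lambda,k)$ and extend continuously to $\lambda=\infty$ in $\re\lambda\ge1/4$. The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:spec}
Let $k=k_*$, and let $\re\lambda\ge1/4$ or $\lambda=\infty$.
\begin{enumerate}
\item[(i)] We have $\mathsf s(2\pi)\ne0$.
\item[(ii)] If $\Theta\in[-2,2]$, then $\lambda$ is real.
\item[(iii)] The equation $\Theta=2$ has exactly one root $\lambda_0$. It is simple, $\lambda_0>1/4$, and $\Theta>2$ on $(\lambda_0,\infty]$. The corresponding periodic solution $\psi^0$ is even under $Y\mapsto\pi-Y$.
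\end{enumerate}
\end{lemma}

We say that $\mathrm G(\gamma,C_0,D)$ holds, where $D\ge1$, if for every $\lambda$ with $\re\lambda=\gamma$ the Dirichlet problem for $\sH_\lambda$ on $I$ has a Green function satisfying
\[
|G(Y,Y')|+|\del_{Y'}G(Y,Y')|\le C_0e^{-|Y-Y'|/D}.
\]
\begin{lemma}\label{lem:green}
There are $\gamma_*\in(1/4,\lambda_0)$ and $C_0$ with the following properties. Let $k=k(N)\to k_*$ be real and let $N$ be large.
\begin{enumerate}
\item[(i)] $\mathrm G(\gamma_N,C_0,N)$ holds for some $\gamma_N\to\gamma_*$.
\item[(ii)] For fixed $\gamma>\lambda_0$, $\mathrm G(\gamma,C_0',D')$ holds with $C_0'$ and $D'$ depending only on $\gamma$.
\end{enumerate}
\end{lemma}

\subsection{Solvability in exponentially weighted spaces}
\begin{proposition}\label{prop:inv}
Let $\gamma\ge1/4$, let $k$ be real, and assume $\mathrm G(\gamma,C_0,D)$. There are $C$ and $C_1$, depending only on $C_0$, such that the following holds for $\bar\sigma\ge C_1D$. If $e^{\gamma\sigma}F\in L_2((\bar\sigma,\infty)\times I)$, then \eqref{OS} has a weak no-slip solution for $\sigma\ge\bar\sigma$ with
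\[
\|\omega(\sigma)\|_{L_2(I)}\le CD\,\sigma^{1/4}e^{-\gamma\sigma}\,\|e^{\gamma\sigma}F\|_{L_2((\bar\sigma,\infty)\times I)} .
\]
\end{proposition}
\begin{proof}
Extend $F$ by zero and multiply $\omega,\psi,F$ by $e^{\gamma\sigma}$. Put
\[
\nu(s)=1/\max\{-s,\bar\sigma\},\qquad\bar\nu=1/\bar\sigma,\qquad\Lambda=\del_s+\gamma+ikU .
\]
We solve $(\Lambda-\nu\Delta_k)\omega=ikU\psi+F$ on $\R\times I$. Unlabeled norms are $L_2$-norms over $\R\times I$ or $\R\times\del I$. Note that $|\nu'|\le\bar\nu\nu$, and that $\bar\nu\le1/C_1$ is small.

\emph{Step 1: Neumann problems.} Let $\omega^f$ and $\omega^g$ solve
\[
(\Lambda-\nu\Delta_k)\omega^f=f,\quad\nu\del_n\omega^f=0,\qquad\qquad(\Lambda-\nu\Delta_k)\omega^g=0,\quad\nu\del_n\omega^g=g .
\]
They are defined by forward solution if the data vanish near $s=-\infty$, and in general by density and the following estimates. Test with $\overline{\omega^f}$ and $\nu^{1/2}\overline{\omega^g}$, respectively, and use the trace inequality
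\[
\|\nu^{1/2}\omega|_{\del I}\|\le C\big(\|\nu^{1/4}\omega\|+\|\nu^{3/4}\del_Y\omega\|\big).
\]
This gives
\begin{align*}
\sup_s\|\omega^f\|_{L_2(I)}+\|\omega^f\|+\|\nu^{1/2}\del_Y\omega^f\|+\|\nu^{1/2}\omega^f|_{\del I}\|&\le C\|f\|,\\
\sup_s\|\nu^{1/4}\omega^g\|_{L_2(I)}+\|\nu^{1/4}\omega^g\|+\|\nu^{3/4}\del_Y\omega^g\|+\|\nu^{1/2}\omega^g|_{\del I}\|&\le C\|g\|.
\end{align*}
Let $\mathsf d=\operatorname{dist}(Y,\del I)$. Testing with $\mathsf d^2\overline{\omega^g}$ gives $\gamma\|\mathsf d\omega^g\|^2\le\|\nu^{1/2}\omega^g\|^2$, and hence
\begin{equation}\label{layer}
\|\mathsf d\,\omega^g\|\le C\bar\nu^{1/4}\|g\| .
\end{equation}

\emph{Step 2: The no-slip constraint.} For $j\in\del I$ let $h_j$ solve $\Delta_kh_j=0$, with value $1$ at $j$ and $0$ at the other endpoint. The $L_2$-norms and boundary derivatives of the $h_j$ are bounded uniformly in $N$. For $\omega=\omega^f+\omega^g$ we have
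\[
(\del_s+\gamma)\int_I\omega h_j=g_j+\int_I(f-ikU\omega)h_j-\sum_{\del I}\nu\omega\,\del_nh_j .
\]
Since $|U|\le\mathsf d$, the terms on the right that contain $\omega^g$ have norm at most $C\bar\nu^{1/4}\|g\|$. A Neumann series therefore yields $g$, linear in $f$ and with $\|g\|\le C\|f\|$, for which the right-hand side vanishes. As $\omega$ grows at most polynomially in $s$, it follows that $\int_I\omega h_j=0$. We write $\cT f$ for this $\omega$.

\emph{Step 3: Comparison with the inviscid problem.} Regard $\Lambda^{-1}$ and $\sH^{-1}$ (with Dirichlet conditions) as Fourier multipliers in $s$, with $\lambda\in\gamma+i\R$. Schur's test gives $\|\sH^{-1}\|\le CD$. Let $\mathcal B=\sH^{-1}\Lambda^{-1}\Delta_k$ and $\tilde G=G/(\lambda+ikU(Y'))$. For $\eta\in W^1_2(I)$, two integrations by parts give
\[
\mathcal B\eta=-\Lambda^{-1}\eta+\int_IK(\cdot,Y')\eta(Y')\,dY'-\sum_{Y'\in\del I}\del_n\tilde G(\cdot,Y')\,\eta(Y').
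\]
Here $K=(\del_{Y'}^2-k^2)\tilde G$ off the diagonal. By \eqref{Hill}, $K$ is a combination of $G$ and $\del_{Y'}G$ with bounded coefficients, so $|K|\le Ce^{-|Y-Y'|/D}$. The integral operator has norm at most $CD$ on $L_2(I)$, and at most $CD^{1/2}$ from $L_1(I)$ to $L_2(I)$. We apply the first bound to $\nu\omega^f$. We apply the second to $\nu\omega^g$, using \eqref{layer} and $\|\eta\|_{L_1(I)}\le C\|(1+\mathsf d)\eta\|_{L_2(I)}$. The boundary sum has norm at most $CD^{1/2}\|\eta|_{\del I}\|$. Altogether,
\[
\|\mathcal B\nu\cT f\|\le C\big(D\bar\nu+(D\bar\nu)^{1/2}\big)\|f\| .
\]
If $C_1$ is large, the equation
\[
\psi=\sH^{-1}\Lambda^{-1}F+\mathcal B\nu\cT(ikU\psi+F)
\]
thus has a solution with $\|\psi\|\le CD\|F\|$, and $\psi$ vanishes on $\del I$. Put $\omega=\cT(ikU\psi+F)$. Then $\Lambda\sH\psi=F+\nu\Delta_k\omega=\Lambda\omega-ikU\psi$, which means $\omega=-\Delta_k\psi$. By Green's formula, $\int_I\omega h_j=0$ now says that $\del_Y\psi=0$ on $\del I$. The asserted bound follows from Step 1.
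\end{proof}

\subsection{Periodic waves}
For small $\rho>0$ we put $\epsilon=\rho^{3/2}$ and $\gamma_\pm=\lambda_0\pm\epsilon$. We always assume $\gamma_->\gamma_*$.

\begin{lemma}\label{lem:cell}
Let $\rho$ be small and let $\sigma_0$ be large, depending on $\rho$. There are functions $\Phi_{k,l}(\sigma,Y)$, $2\pi$-periodic in $Y$ and holomorphic in $|k-k_*|<\rho^2$, $|l|<\rho$, such that $e^{ilY}\Phi_{k,l}$ solves \eqref{OS} with $F=0$ for $\sigma\ge\sigma_0$, and
\[
\|\Phi_{k,l}(\sigma)\|_{C^m}+\|\del_\sigma\Phi_{k,l}(\sigma)\|_{C^m}\le C_me^{-\gamma_-(\sigma-\sigma_0)}\qquad(m\in\mathbb N).
\]
The function $\Phi=\Phi_{k_*,0}$ is even under $Y\mapsto\pi-Y$, and $\int_{\sigma_0}^{\sigma_0+1}\|\Phi\|_{L_2}^2\,d\sigma\ge c>0$. The constants do not depend on $\sigma_0$.
\end{lemma}
\begin{proof}
We work on $\R\times\R/2\pi\mathbb Z$ with
\[
\nu=1/\max\{-s,\sigma_0\},\qquad A=k^2-(\del_Y+il)^2,\qquad\Lambda=\del_s+\gamma_-+ikU .
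\]
By the energy estimate and induction on $m$, the operator $\mathcal S=(\Lambda+\nu A)^{-1}$ maps $L_2(W_2^m)$ into $L_2(W^m_2)\cap L_\infty(W^m_2)$, uniformly in $\sigma_0$. It depends holomorphically on $(k,l)$. Since $A^{-1}\Lambda^{-1}A$ is bounded on $L_2$,
\[
A^{-1}(\Lambda^{-1}-\mathcal S)=(A^{-1}\Lambda^{-1}A)\,\nu\mathcal S=O(1/\sigma_0).
\]

The symbol of $1-ikUA^{-1}\Lambda^{-1}$ is a compact perturbation of the identity and tends to the identity as $\lambda\to\infty$. It has a kernel only if $\Theta(\lambda,k)=2\cos2\pi l$. This is impossible for $\re\lambda=\gamma_-$. Indeed, $|\Theta(\lambda,k_*)-2|\ge c\epsilon$ on this line by Lemma \ref{lem:spec}(iii), whereas varying $k$ and $l$ produces changes of order $\rho^2\ll\epsilon$. Hence, for large $\sigma_0$, the operator
\[
\mathcal P=\Lambda+\nu A-ikUA^{-1}
\]
has the uniformly bounded holomorphic inverse $\mathcal S(1-ikUA^{-1}\mathcal S)^{-1}$. Iterating $\omega=\mathcal S(ikUA^{-1}\omega+f)$ gives bounds for $\omega=\mathcal P^{-1}f$ in every $L_\infty(W^m_2)$ if $f$ is smooth with compact support.

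Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. With $\tilde s=s+\sigma_0$ and $\omega^0=-\Delta_{k_*}\psi^0$, set
\[
f=\chi'(\tilde s)e^{\epsilon\tilde s}\omega^0,\qquad\Phi_{k,l}=e^{\gamma_-\tilde s}A^{-1}\mathcal P^{-1}f .
\]
Since $f=0$ for $\sigma\ge\sigma_0$, we obtain the equation and the upper bounds. At $(k_*,0)$ the operator $\mathcal P$ commutes with the reflection, and $\mathcal P(\chi(\tilde s)e^{\epsilon\tilde s}\omega^0)=f+O(1/\sigma_0)$ in $L_2$. This proves the symmetry and the lower bound.
\end{proof}

\subsection{Waves with prescribed envelope}
\begin{proposition}\label{prop:wave}
For $d\in(0,\pi)$ there is $\rho>0$ such that the following holds for all large $\sigma_0$. Let $b\in C_c^\infty(d,2\pi-d)$, let $k=k_*+O(1/N)$ be real, and let $\gamma_0<\gamma_*$. For large $N$, equation \eqref{OS} with $F=0$ has a smooth no-slip solution for $\sigma>\sigma_0$ with
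\[
\|\psi(\sigma)-b(\cdot/N)\Phi(\sigma)\|_{C^1(\overline I)}\le CN^{-1}e^{-\gamma_0\sigma},
\]
where $C$ does not depend on $N$.
\end{proposition}
\begin{proof}
Let $C_1$ be the constant of Proposition \ref{prop:inv} for the $C_0$ of Lemma \ref{lem:green}(i). Choose $\rho$ so small that
\begin{equation}\label{rho}
2C_1\epsilon<\rho d/16 .
\end{equation}

\emph{Step 1: A wave packet.} With $\hat b(\xi)=\int b(y)e^{-i\xi y}\,dy$, the function
\[
\psi^{\rm p}=\frac N{2\pi}\int_{-\rho/2}^{\rho/2}\hat b(Nl)\,e^{ilY-dNl^2/\rho}\,\Phi_{k,l}(\sigma,Y)\,dl
\]
solves the homogeneous equation for $Y\in\R$. Substitute $l=\xi/N$. The rapid decay of $\hat b$ and the Lipschitz dependence of $\Phi_{k,l}$ on $(k,l)$ give
\[
\psi^{\rm p}=b(Y/N)\Phi+O(N^{-1}e^{-\gamma_-\sigma})\quad\text{in }C^1 .
\]
For $0\le Y\le2$, insert the definition of $\hat b$ and note that $Y-Ny\le-dN/2$ on the support of $b$. Replace $[-\rho/2,\rho/2]$ by the other three sides of the rectangle of height $\rho/4$ below it. On the horizontal side,
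\[
\big|e^{il(Y-Ny)-dNl^2/\rho}\big|\le e^{-\rho dN/8+\rho dN/16},
\]
and on the vertical sides this factor is at most $e^{-3\rho dN/16}$. Near the other wall use the rectangle above the real axis. Thus, within distance $2$ of $\del I$, the functions $\psi^{\rm p}$ and $\del_s\psi^{\rm p}$ and their $Y$-derivatives are $O(\delta_Ne^{-\gamma_-\sigma})$, where $\delta_N=Ne^{-\rho dN/16}$.

Cutting $\psi^{\rm p}$ off in these two zones gives a no-slip function $\psi^{\rm c}$. It solves \eqref{OS} with a residual $F$ that satisfies $\|F(\sigma)\|_{L_2(I)}\le C\delta_Ne^{-\gamma_-\sigma}$.

\emph{Step 2: Correction in the distant past.} Put $\sigma_1=C_1N$ and $\gamma=\gamma_N<\gamma_-$. By Proposition \ref{prop:inv} and Lemma \ref{lem:green}(i), there is a solution $\psi_1$ with source $-F$ for $\sigma\ge\sigma_1$ such that
\[
\|\omega_1(\sigma)\|_{L_2(I)}\le CN\delta_N\,\sigma^{1/4}e^{-\gamma_-\sigma_1-\gamma(\sigma-\sigma_1)} .
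\]
Let $\zeta(\sigma)$ increase smoothly from $0$ to $1$ on $[\sigma_1,\sigma_1+1]$. Then $\psi^{\rm c}+\zeta\psi_1$ has the residual $F_2=(1-\zeta)F+(\del_s\zeta)\omega_1$. It vanishes for $\sigma\ge\sigma_1+1$, and $\|F_2(\sigma)\|_{L_2(I)}\le CN^2\delta_Ne^{-\gamma_-\sigma}$.

\emph{Step 3: Correction of the remainder.} By Lemma \ref{lem:green}(ii), Proposition \ref{prop:inv} applies with $\gamma=\gamma_+$ and $\bar\sigma=\sigma_0$, provided that $\sigma_0$ is large in terms of $\rho$. It yields a solution $\psi_2$ with source $-F_2$ and
\[
\|\omega_2(\sigma)\|_{L_2(I)}\le CN^2\delta_Ne^{2\epsilon\sigma_1}\,\sigma^{1/4}e^{-\gamma_+\sigma}.
\]
By \eqref{rho}, both corrections are $O(e^{-cN}e^{-\gamma_0\sigma})$ for some $c>0$. Since $\|\psi_j\|_{C^1}\le C\|\omega_j\|_{L_2}$ uniformly in $N$, the function $\psi=\psi^{\rm c}+\zeta\psi_1+\psi_2$ satisfies the estimate. It is smooth by the regularity theory of the linear Stokes system.
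\end{proof}

\section{The nonlinear problem}\label{sec:nonlin}
We fix $d$, $\rho$ and $\sigma_0$ as in Proposition \ref{prop:wave}. We also fix $1/4<\gamma_1<\gamma_*$ and put
\[
\varpi=\sigma^{1/8}e^{-\gamma_1\sigma}.
\]

\subsection{Periodic flows and their Reynolds stress}
Consider planar flows with zero mean on the torus $(X,Y)\in\R/(2\pi/k_*)\mathbb Z\times\R/2\pi\mathbb Z$. We write $\langle\cdot\rangle$ for the mean over this torus and $\nabla^\perp=(\del_Y,0,-\del_X)$. Let
\[
\Psi=\re(e^{ik_*X}\Phi),\qquad\sw=\nabla^\perp\Psi,
\]
continued to $\sigma<\sigma_0$ as a solution of the linearized equations.

\begin{lemma}\label{lem:stress}
There is a family of Navier--Stokes solutions on this torus,
\[
\su=\sigma Ue_1+a\sw+\sr(a),\qquad\sr=\nabla^\perp\Xi,\qquad\tau\in\R,
\]
which is smooth in $a\in\R$ and satisfies $\Xi(0)=0$. Locally uniformly in $a$, all derivatives with respect to $(X,Y,a)$ of $\Psi$ are $O(\varpi)$, and those of $(1+\sigma)\Xi$ are $O(\varpi^2)$. The stress
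\[
R(a)=\int_\R\langle\su\otimes\su-\sigma^2U^2e_1\otimes e_1\rangle\,d\tau
\]
has the form $\diag(R_{11},0,R_{33})$. If $\sigma_0$ is large, then $R_{33}(\sigma_0^{3/4})\ge c\sigma_0^{1/2}$, with $c>0$ independent of $\sigma_0$.
\end{lemma}
\begin{proof}
The remainder has to solve
\[
\del_\tau\sr-\Delta\sr+\su\cdot\nabla\sr+\sr\cdot\nabla(\sigma Ue_1+a\sw)+\nabla\pi=-a^2\,\sw\cdot\nabla\sw .
\]
We solve this two-dimensional problem with zero data at $\tau=-j$. For $\sigma\ge\sigma_0$,
\[
\del_s\|\sr\|_{L_2}\le\Big(\frac12+\frac{C|a|}{\sigma_0}e^{-\gamma_-(\sigma-\sigma_0)}\Big)\|\sr\|_{L_2}+\frac{Ca^2}{\sigma_0}e^{-2\gamma_-(\sigma-\sigma_0)} .
\]
Since $2\gamma_->1/2$, it follows that
\begin{equation}\label{rem}
\|\sr\|_{L_2}\le Ca^2\sigma_0^{-1}e^{C|a|/\sigma_0}e^{-2\gamma_-(\sigma-\sigma_0)},
\end{equation}
with $C$ independent of $j$ and $\sigma_0$.

In the rest of this paragraph constants may depend on $a$ and $\sigma_0$. The vorticity equation gives $\del_s\|\curl\sr\|_{L_2}\le Ce^{-2\gamma_-\sigma}$. Duhamel's formula for the heat semigroup then gains half a derivative at a time, at the cost of a factor $\sigma$. Hence $\sr=O(e^{-2\gamma_*\sigma})$ in every $C^m$. The $a$-derivatives of $\sr$ solve the equation linearized at $\su$. Their sources are bilinear in $\sw$ and in $a$-derivatives of $\sr$ of lower order, so they obey the same bounds by induction. Differences of two solutions grow at most like $Ce^{s/2}$, and $2\gamma_*>1/2$, so the solutions converge as $j\to\infty$. For $\sigma\le\sigma_0$ the standard energy estimates on the torus apply. The first Stokes eigenvalue is $1/2$, so $\sw$, $\su$ and all their derivatives with respect to $(X,Y,a)$ are $O(e^{-\tau/4})=O(\sigma^{1/4})$.

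The stream functions $-\sigma\cos Y$ and $\Psi$ are odd under $(X,Y)\mapsto(X+\pi/k_*,\pi-Y)$. Hence so is $\Xi$, and $\langle\su_1\su_3\rangle=0$. Finally, let $a=\sigma_0^{3/4}$. Then \eqref{rem} gives $\|\sr\|_{L_2}\le C\sigma_0^{1/2}\ll a$. Since $\langle\sw_3^2\rangle=k_*^2\langle|\Phi|^2\rangle/2$, Lemma \ref{lem:cell} yields
\[
R_{33}(a)\ge\int_{\sigma_0}^{\sigma_0+1}\langle(a\sw_3+\sr_3)^2\rangle\frac{d\sigma}\sigma\ge\frac{ca^2}{\sigma_0}.\qedhere
\]
\end{proof}

We set
\[
B(a)=R_{33}(a)\,\mathrm{Id}-R(a)=\diag\big(R_{33}(a)-R_{11}(a),\,R_{33}(a),\,0\big).
\]
This is a smooth function of $a$ with $B(0)=0$.

\subsection{Ancient solutions}
An \emph{envelope} is a real function $a(x,y)=\sum_ma_m(y)e^{im\cdot x}$, where the sum is finite and $a_m\in C_c^\infty(d,2\pi-d)$.

\begin{proposition}\label{prop:anc}
For every envelope $a$ we have $\PP\dv B(a)\in\cC$.
\end{proposition}
\begin{proof}
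Choose $\alpha=(\alpha_1,0)$ in the dual lattice with $\alpha_1=k_*N+O(1)$, and let $\bar u=N\sigma\sin(Ny)e_1$. For a function $g(\tau,X,Y,a)$ define the family
\[
g^\sharp=g\big(N^2t,(\alpha_1x_1+\theta)/k_*,Ny,a(x,y)\big).
\]
Up to terms of order one, $\del_1$ and $\del_y$ act on $g^\sharp$ as $N\del_X$ and $N\del_Y$. The operators $\del_2$ and $Z$ produce only terms of order one. All $O$-terms below refer to $\|\cdot\|_{\alpha,\infty}$ and are uniform in $N$.

\emph{Step 1: An exact linear solution.} For each $m$ occurring in $a$, put
\[
\kappa=(\alpha+m)/N,\qquad k=|\kappa|,\qquad\hat\kappa=\kappa/k .
\]
Then $k=k_*+O(1/N)$, $\kappa_2=O(1/N)$ and $\kappa_1/k=1+O(N^{-2})$. Let $\psi$ be given by Proposition \ref{prop:wave} with $b=a_m$ and $\gamma_0\in(\gamma_1,\gamma_*)$. We evaluate it at $\sigma\kappa_1/k$ instead of $\sigma$, which amounts to a shift of $\tau$. Let $\hat\kappa^\perp$ be a horizontal unit vector orthogonal to $\kappa$. The field
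\[
w_m=Ne^{i(\alpha+m)\cdot x}\big(\del_Y\psi\,\hat\kappa-ik\psi\,e_3+\eta\,\hat\kappa^\perp\big)
\]
solves the three-dimensional equations linearized at $\bar u$, provided that
\[
\del_s\eta+i\kappa_1U\eta-\sigma^{-1}\Delta_k\eta=ik\,(e_1\cdot\hat\kappa^\perp)\,U'\psi,\qquad\eta|_{\del I}=0 .
\]
The source is $O(N^{-1}\varpi)$, and the homogeneous evolution is a contraction in $L_\infty(I)$. Duhamel's formula from $s=-\infty$ thus gives a solution $\eta=O(N^{-1}\varpi)$. Therefore $w^{\rm lin}=\re\sum_me^{i\theta}w_m$ is an exact no-slip solution of the linearized equations for $\sigma\ge\sigma_0+1$, and
\[
w^{\rm lin}=N(a\sw)^\sharp+O(\varpi).
\]

\emph{Step 2: An approximate solution.} Write $\nabla^\perp=(\del_y,0,-\del_1)$ on $\Omega$. Let $\chi(\sigma)$ increase smoothly from $0$ to $1$ on $[\sigma_0+1,\sigma_0+2]$, and put
\[
W=\chi\,w^{\rm lin}+(1-\chi)\nabla^\perp(a\Psi)^\sharp+\nabla^\perp\Xi^\sharp .
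\]
This family is solenoidal and vanishes on $\del\Omega$. With $\mathsf v=a\sw+\sr$ we have $W=N\mathsf v^\sharp+O(\varpi)$.

Let $\mathcal L=\del_t-\Delta+\bar u\cdot\nabla+(\cdot)\cdot\nabla\bar u$. Applied to the first two terms of $W$, the operator $\mathcal L$ gives a gradient plus $O(N^2\varpi^2)$. Indeed, $w^{\rm lin}$ is exact. The remaining contributions are supported in $\sigma\le\sigma_0+2$, and there the terms of order $N^3$ cancel by the equation for $\sw$, leaving $O(N^2\sigma^{1/4})$. By the equation for $\sr$ and Lemma \ref{lem:stress},
\[
\mathcal L\nabla^\perp\Xi^\sharp=-\dv\big(N^2(\mathsf v\otimes\mathsf v)^\sharp\big)-\nabla(N^2\pi^\sharp)+O(N^2\varpi^2).
\]
Hence $\bar u+W$ solves \eqref{NS} with a right-hand side $f+\dv F$, where
\[
f=O(N^2\varpi^2),\qquad F=W\otimes W-N^2(\mathsf v\otimes\mathsf v)^\sharp=O(N\varpi^2).
\]

\emph{Step 3: The exact solution.} Apply Lemma \ref{lem:energy} with $z=0$ at $\tau=-j$, and put $E=\|z\|_\alpha^2$. Choose $\delta\in(0,1)$ with $(4-\delta)\gamma_1>1$. Since $\|\del_y\bar u\|_{L_\infty}=N^2\sigma$ and $\del_\tau\sigma=-\sigma$, inequality \eqref{energy} implies
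\[
\del_\tau(e^\sigma E)\le C\big(\varpi^\delta+N^{-2}E^2\big)e^\sigma E+Ce^\sigma\varpi^{4-\delta}.
\]
Both $\varpi^\delta$ and $e^\sigma\varpi^{4-\delta}$ are integrable over $\tau\in\R$. As long as $e^\sigma E\le\sqrt N$ and $\tau\le\sqrt N$, the integral of $N^{-2}E^2$ is bounded as well. Gronwall's lemma and a continuity argument give, for large $N$,
\[
\|z\|_\alpha^2\le Ce^{-\sigma}\qquad\text{for }\tau\le\sqrt N,
\]
with $C$ independent of $j$ and $N$. We let $j\to\infty$ along a subsequence and use the Aubin--Lions lemma. This gives a family $u_N=\bar u+W+z$ of smooth solutions on $(-\infty,t_N]$, where $t_N=N^{-3/2}$, with the same bound. They satisfy \eqref{past}, so $u_N^0(t_N)\in\cA$. At $t=t_N$ we have $\sigma=e^{-\sqrt N}$, so $\|u_N(t_N)\|_\alpha$ is bounded in $N$.

\emph{Step 4: The limit $N\to\infty$.} Take $\theta=0$, and let $\phi\in C_c^\infty(\Omega)$ be solenoidal. Since $\bar u$ solves \eqref{NS},
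\[
(u_N(t_N)-\bar u(t_N),\phi)=N^{-2}\int_{-\infty}^{\sqrt N}\Big[(W+z,\Delta\phi)+(u_N\otimes u_N-\bar u\otimes\bar u,\nabla\phi)\Big]d\tau .
\]
By Steps 2 and 3, the right-hand side equals
\[
\int_{-\infty}^{\sqrt N}\big((\su\otimes\su-\sigma^2U^2e_1\otimes e_1)^\sharp,\nabla\phi\big)\,d\tau+O(N^{-1/2}).
\]
By the Riemann--Lebesgue lemma and dominated convergence, this tends to
\[
(R(a),\nabla\phi)=(\dv B(a),\phi).
\]
Thus $u_N^0(t_N)\wto\PP\dv B(a)$, and Lemma \ref{lem:closed} completes the proof.
\end{proof}

\subsection{Density}
\begin{theorem}[Density of ancient solutions]\label{thm:main}
For every $v\in\cV$ and $\varepsilon>0$ there is a smooth solution $u$ of \eqref{NS} on $(-\infty,0]\times\overline\Omega$ with
\[
\|u(0)-v\|_{W^1_2}<\varepsilon .
\]
It can be chosen to satisfy \eqref{past}.
\end{theorem}
\begin{proof}
\emph{Step 1: Convexification.} Let $\mathbb Y$ be the space of matrix fields $\diag(M_1,M_2,0)$ with entries in $L_2(d,2\pi-d;W^3_2(\T^2))$, extended by zero. The divergence of such a field contains no $y$-derivative, so $\PP\dv\colon\mathbb Y\to\mathbb X$ is bounded.

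Let $a_1,\dots,a_J$ be envelopes, and let $t_j\ge0$ with $\sum t_j=1$. Using thin interlaced intervals, choose cutoffs $\chi_j^n\in C_c^\infty(d,2\pi-d)$ with values in $[0,1]$ and with supports disjoint in $j$, such that
\[
\chi_j^n\wto t_j,\qquad|\{0<\chi_j^n<1\}|\to0\qquad(n\to\infty).
\]
Then $\sum_j\chi_j^n(y)a_j$ is an envelope, and $B(\sum_j\chi_j^na_j)\wto\sum_jt_jB(a_j)$ in $\mathbb Y$. Let $\mathcal K$ be the closed convex hull in $\mathbb Y$ of all fields $B(a)$. By Proposition \ref{prop:anc} and Lemma \ref{lem:closed}, $\PP\dv$ maps $\mathcal K$ into $\cC$.

Let $B_0=B(\sigma_0^{3/4})$, a constant matrix. For every measurable $E\subset\T^2\times(d,2\pi-d)$, the field $1_EB_0$ is an $L_2$-limit of fields $B(a)$ with uniformly bounded envelopes $a$. Hence $hB_0$ is an $L_2$-limit of elements of $\mathcal K$ whenever $h\in C_c^\infty(\T^2\times(d,2\pi-d))$ and $0\le h\le1$. The set $\mathcal K$ is invariant under horizontal translations, and hence under mollification in $x$. Mollification turns $L_2$-convergence into convergence in $\mathbb Y$. Letting the mollifier shrink, we get $hB_0\in\mathcal K$, and so $\PP(B_0\nabla h)\in\cC$.

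Now take $d=1/j$. By Lemma \ref{lem:stress} we can choose $\sigma_0$ such that the resulting matrix $B_j$ has norm at least $j$. Along a subsequence,
\[
B_j/|B_j|\to B_*=\diag(b_1,b_2,0)\ne0 .
\]
Adding a function of $y$ to $h$ does not change $B_j\nabla h$, so the sign condition on $h$ can be dropped. Applying the above to $h/|B_j|$ and using Lemma \ref{lem:closed}, we conclude that
\begin{equation}\label{space}
\PP(B_*\nabla h)\in\cC\qquad\text{for all real }h\in C_c^\infty(\Omega).
\end{equation}

\emph{Step 2: Saturation.} Let $\cC_0$ be the set of $v\in\mathbb X$ such that $v+\PP(B_*\nabla h)\in\cC$ for all $h\in C_c^\infty(\Omega)$. It is closed in $\mathbb X$ and contains $0$ by \eqref{space}.

Let $\xi\in\R^3\setminus\{0\}$ have its horizontal part $\xi'$ in the dual lattice. Write $B_*\xi=\mu\xi+w$ with $w\perp\xi$, and choose $\mathbf c$ with $\xi\times\mathbf c=w$. For $g\in C_c^\infty(\Omega)$ put
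\[
\alpha_n=n\xi',\qquad\varphi=n\xi\cdot(x,y)+\theta,\qquad W_n=e^{-n^2|\xi|^2t}\curl(g\cos\varphi\;\mathbf c).
\]
The leading term of $W_n$ is $-ne^{-n^2|\xi|^2t}g\sin\varphi\;w$. The terms of order $n^3$ cancel both in $\del_tW_n-\Delta W_n$ and in $W_n\cdot\nabla W_n$. Hence the bounds in Lemma \ref{lem:kick} hold, and
\[
\int_0^\infty f_n^0\,dt\wto\frac1{4|\xi|^2}\dv(g^2\,w\otimes w).
\]
Moreover,
\[
\PP\big(B_*\nabla(g\cos\varphi)\big)=W_n(0)+\PP(\Gamma\cos\varphi),\qquad\Gamma=(B_*-\mu)\nabla g-\nabla g\times\mathbf c .
\]
The family $\PP(\Gamma\cos\varphi)$ is bounded in $\|\cdot\|_{\alpha_n}$ and tends weakly to zero. For $v\in\cC_0$ we apply Lemma \ref{lem:kick} with $v_n=v+\PP(B_*\nabla h)+\PP(\Gamma\cos\varphi)$. After rescaling $g$, we obtain
\begin{equation}\label{sat}
v\in\cC_0\quad\Longrightarrow\quad v-\PP\dv(g^2\,w\otimes w)\in\cC_0 .
\end{equation}

The directions of the vectors $\pm w$ obtained in this way are dense in the sphere. Indeed, let $w_0$ be a unit vector that is not an eigenvector of $B_*$. Such vectors are dense, because $B_*$ is not a multiple of the identity. The compression of $B_*$ to $w_0^\perp$ has an eigenvector $\xi$ that is not an eigenvector of $B_*$. For this $\xi$, the vector $w$ is a nonzero multiple of $w_0$. Finally, the directions of the admissible $\xi$ are dense. As $\cC_0$ is closed, \eqref{sat} holds for every $w\in\R^3$.

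For an orthonormal basis $w,w',w''$ we have $-w\otimes w=w'\otimes w'+w''\otimes w''-\mathrm{Id}$, and $\PP\dv$ annihilates scalar multiples of $\mathrm{Id}$. Also, every function in $C_c^\infty(\Omega)$ is a difference of two squares of such functions. Iterating \eqref{sat}, we find that $\PP\dv M\in\cC_0\subset\cC$ for every symmetric matrix field $M\in C_c^\infty(\Omega)$.

\emph{Step 3: Conclusion.} Suppose that $v\in\mathbb X$ is orthogonal in $\mathbb X$ to all these fields. Then each horizontal Fourier mode of $v$ has vanishing symmetric gradient. Thus $v$ is a periodic rigid motion, that is, a constant. Therefore $\cC$ contains every $v\in\mathbb X$ with $\int_\Omega v=0$.

For general $v\in\mathbb X$, let $\mathbf c=-|\T^2|^{-1}\int_\Omega v$, which is a horizontal vector. For odd $n$ put
\[
W_n=\frac n4\,e^{-n^2t/4}\sin(ny/2)\,\mathbf c .
\]
Then $f_n=0$ and $\int_\Omega(v+W_n(0))=0$, so Lemma \ref{lem:kick} gives $v\in\cC$. If $v\in\mathbb X\cap\cV$, its solution is continuous in $\cV$ at $t=0$, whence $v\in\overline\cA$. Since $\mathbb X\cap\cV$ is dense in $\cV$, we have $\overline\cA=\cV$.
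\end{proof}

The answer to the question of Bardos and Tartar for \eqref{NS} follows at once.

\begin{theorem}[Density of the range]\label{thm:range}
Let $T>0$. The values $u(T)$ of smooth solutions of \eqref{NS} on $[0,T]$ are dense in $\cV$ and in $H$. Moreover, every regular solution on $[0,T]$ with $u(0)\in\cV$ is a limit in $C([0,T];\cV)$ of smooth solutions defined on $(-\infty,T]$.
\end{theorem}
\begin{proof}
For the first claim, translate the solutions of Theorem \ref{thm:main} in time. For the second, approximate $u(0)$ by Theorem \ref{thm:main} and apply Lemma \ref{lem:std}.
\end{proof}

\appendix
\section{The Rayleigh equation for the sinusoidal profile}\label{app}
\begin{proof}[Proof of Lemma \ref{lem:spec}]
Let $k=k_*$. At $\lambda=\infty$ we have $\Theta=2\cosh2\pi k>2$ and $\mathsf s(2\pi)\ne0$, so we may assume that $\lambda$ is finite.

(i) Suppose that $\mathsf s(2\pi)=0$. Let $P$ be the Dirichlet inverse of $-\Delta_k$ on $(0,2\pi)$, and let $M=1-P$. Then $\lambda\omega=-ikUM\omega$ for some $\omega\ne0$. The operator $M$ has the eigenvalue $-1/3$ with eigenfunction $\phi=\pi^{-1/2}\sin(Y/2)$, and it is positive on $\phi^\perp$. The function $f=U\phi$ is orthogonal to $\phi$ and satisfies $\|f\|^2=1/2$ and $\|f'\|^2=5/8$. By the Cauchy--Schwarz inequality,
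\[
(Pf,f)\ge\frac{\|f\|^4}{\|f'\|^2+k^2\|f\|^2}=\frac27,\qquad\text{so that}\qquad(Mf,f)\le\frac3{14}.
\]
Write $\omega=c\phi+\omega^+$ with $\omega^+\perp\phi$, and pair the equation with $|M|\omega$. Only the cross terms contribute to the real part, and therefore
\[
\re\lambda\,\Big(\frac{|c|^2}3+(M\omega^+,\omega^+)\Big)\le\frac{2k|c|}3\,(Mf,f)^{1/2}(M\omega^+,\omega^+)^{1/2}.
\]
It follows that $(\re\lambda)^2\le k^2(Mf,f)/3\le1/28<1/16$, a contradiction.

(ii) If $\Theta=2\cos2\pi l$ with $0\le l\le1/2$, there is a Floquet solution with vorticity $\omega=\sum_n\omega_ne^{i(n+l)Y}$. It satisfies
\begin{equation}\label{tri}
\lambda\omega_n=\frac k2\,(m_{n+1}\omega_{n+1}-m_{n-1}\omega_{n-1}),\qquad m_n=1-\frac1{k^2+(n+l)^2}.
\end{equation}
The real matrix on the right is skew with respect to the form $[\omega,\omega']=\sum m_n\omega_n\overline{\omega_n'}$.

If $l\le1-k$, then only $m_0$ is negative. Suppose there were two independent eigenvectors with eigenvalues in the open right half-plane. The form would vanish on their span. A nonzero vector of this span with $\omega_0=0$ would satisfy $m_n\omega_n=0$ for all $n$ and would thus lie in the kernel, which is impossible. So there is at most one such eigenvalue, and it is real.

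If $1-k<l\le1/2$, then exactly $m_0$ and $m_{-1}$ are negative. Multiply \eqref{tri} by $|m_n|\overline{\omega_n}$, sum over $n$ and take real parts. Only the index pairs $(0,1)$ and $(-2,-1)$ survive, so
\[
\re\lambda\le\frac k2\max\{|m_0|m_1,\,|m_{-1}|m_{-2}\}^{1/2}.
\]
Here $|m_0|\le1/\sqrt2$, $m_1\le7/11$, $|m_{-1}|\le1/3$ and $m_{-2}\le1$. Both products are smaller than $1/2$, and hence $\re\lambda<1/4$.

(iii) Let $l=0$, so that $m_0=-1$ and $1/m_n=(2n^2+1)/(2n^2-1)$. For $\zeta=2\lambda/k>0$, define $t_n$, $n\ge1$, by the convergent continued fraction
\[
t_n=\zeta/m_n+1/t_{n+1}.
\]
These numbers are continuous in $\zeta$ and have a limit greater than $1$ as $n\to\infty$. Put $p_0=1$, $p_n=-p_{n-1}/t_n$ and $p_{-n}=(-1)^np_n$. Then $\omega_n=p_n/m_n$ decays exponentially, and $\omega$ is even under $Y\mapsto\pi-Y$. Equation \eqref{tri} holds for $n\neq0$, and it holds for $n=0$ if $\zeta t_1=2$.

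At $\lambda=1/4$ we have $\zeta^2=1/2$, and $c_n=t_n/\zeta$ satisfies $c_n=1/m_n+2/c_{n+1}$. From $c_6>1$ we obtain successively
\[
c_5<4,\qquad c_4>\tfrac32,\qquad c_3<\tfrac{19}{17}+\tfrac43<\tfrac52,\qquad c_2>\tfrac97+\tfrac45>2,\qquad c_1<4 .
\]
Thus $\zeta t_1=c_1/2<2$ at $\lambda=1/4$, whereas $\zeta t_1\to\infty$ as $\lambda\to\infty$. So there is a root $\lambda_0>1/4$, and it is unique by the proof of (ii).

For real $\lambda$ and $k$, complex conjugation of the potential in \eqref{Hill} is the same as the reflection $Y\mapsto-Y$. Therefore $\Theta$ is real, and $\Theta>2$ on $(\lambda_0,\infty]$. If $\lambda_0$ were a multiple root, values slightly below $2$ would be attained at two or more distinct points near $\lambda_0$, approaching it from different directions. By (ii) all of these points are real, so one of them would lie to the right of $\lambda_0$. This is impossible.
\end{proof}

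\begin{proof}[Proof of Lemma \ref{lem:green}]
Write $\Theta=2\cos\vartheta$ and $L=2\pi N$. Suppose that $|\sin\vartheta|\ge c$. The monodromy matrix is then diagonalizable with bounded condition number, so
\[
|\mathsf s(Y)|+|\mathsf s'(Y)|\le Ce^{|\im\vartheta||Y|/2\pi},\qquad\mathsf s(L)=\mathsf s(2\pi)\frac{\sin N\vartheta}{\sin\vartheta}.
\]
The Green function is
\[
G(Y,Y')=-\frac{\mathsf s(\min\{Y,Y'\})\,\mathsf s(\max\{Y,Y'\}-L)}{\mathsf s(L)} .
\]
By Lemma \ref{lem:spec}(i) and compactness, $|\mathsf s(2\pi)|\ge c$ for $\re\lambda\ge1/4$ and $k$ near $k_*$. Consequently, if
\begin{equation}\label{sin}
|\sin\vartheta|\ge c\qquad\text{and}\qquad|\sin N\vartheta|\ge ce^{N|\im\vartheta|},
\end{equation}
then $|G|+|\del_{Y'}G|\le Ce^{-|\im\vartheta||Y-Y'|/2\pi}$.

On a line $\re\lambda=\gamma>\lambda_0$, Lemma \ref{lem:spec} and compactness give $|\im\vartheta|\ge c(\gamma)>0$ for $k$ near $k_*$. This implies \eqref{sin} and proves (ii).

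For (i), choose $\gamma_*<\lambda_0$ so close to $\lambda_0$ that $\gamma_*>1/4$, $\Theta(\gamma_*,k_*)\in(-2,2)$ and $\del_\lambda\Theta(\gamma_*,k_*)\ne0$. Near $(\gamma_*,k_*)$ we may take $\vartheta$ holomorphic and real for real arguments, with $\sin\vartheta\ne0$ and $\del_\lambda\vartheta\ne0$. There is $\gamma_N=\gamma_*+O(1/N)$ such that $\cos N\vartheta(\gamma_N,k)=0$. For $\lambda=\gamma_N+i\xi$ with $|\xi|\le\xi_0$ small, we have
\[
\re\vartheta=\vartheta(\gamma_N,k)+O(\xi^2),\qquad|\im\vartheta|\ge c|\xi| .
\]
Now use $|\sin N\vartheta|^2=\sin^2(N\re\vartheta)+\sinh^2(N\im\vartheta)$. If $|\xi|\le N^{-3/4}$, the first term is at least $1/2$. If $N^{-3/4}\le|\xi|\le\xi_0$, then $N|\im\vartheta|\ge1$. In both cases \eqref{sin} holds. For $|\xi|\ge\xi_0$, Lemma \ref{lem:spec}(ii) and compactness give $|\im\vartheta|\ge c$, and \eqref{sin} holds again. Thus $G$ and $\del_{Y'}G$ are bounded uniformly in $N$. Since $|Y-Y'|\le2\pi N$, this proves (i).
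\end{proof}

\begin{thebibliography}{CFKM97}
\bibitem[AS05]{AS} A.~Agrachev and A.~Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005), 108--152.
\bibitem[And89]{An} C.~R. Anderson, \emph{Vorticity boundary conditions and boundary vorticity generation for two-dimensional viscous incompressible flows}, J. Comput. Phys. 80 (1989), 72--97.
\bibitem[BLT26]{BLT} D.~Barnes, S.~Liew and E.~S. Titi, \emph{The Bardos--Tartar conjecture for the Navier--Stokes equations}, arXiv:2610.21530.
\bibitem[BP08]{BP} J.~Bourgain and N.~Pavlovi\'c, \emph{Ill-posedness of the Navier--Stokes equations in a critical space in 3D}, J. Funct. Anal. 255 (2008), 2233--2247.
\bibitem[BT73]{BT} C.~Bardos and L.~Tartar, \emph{Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines}, Arch. Rational Mech. Anal. 50 (1973), 10--25.
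\bibitem[CFKM97]{CFKM} P.~Constantin, C.~Foias, I.~Kukavica and A.~J. Majda, \emph{Dirichlet quotients and 2D periodic Navier--Stokes equations}, J. Math. Pures Appl. 76 (1997), 125--153.
\bibitem[CP25]{CP} M.~P. Coiculescu and S.~Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.
\bibitem[Gre00]{Gr} E.~Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.
\bibitem[GT15]{GT} Y.~Guo and E.~S. Titi, \emph{On the backward behavior of some dissipative evolution equations}, arXiv:1502.07434.
\bibitem[HLZ26]{HLZ} F.~Huang, Z.~Liu and Y.~Zhuo, \emph{Global controllability of the Navier--Stokes equations with no-slip walls}, arXiv:2612.21185.
\bibitem[HQSZ26]{HQSZ} T.~Y. Hou, X.~Qin, P.~Song and W.~Zhang, \emph{A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations}, arXiv:2611.06117.
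\bibitem[Ift99]{If} D.~Iftimie, \emph{The resolution of the Navier--Stokes equations in anisotropic spaces}, Rev. Mat. Iberoamericana 15 (1999), 1--36.
\bibitem[LL11]{LL} Y.~C. Li and Z.~Lin, \emph{A resolution of the Sommerfeld paradox}, arXiv:0904.4676.
\bibitem[MS61]{MS} L.~D. Meshalkin and Ya.~G. Sinai, \emph{Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid}, J. Appl. Math. Mech. 25 (1961), 1700--1705.
\bibitem[Soh01]{So} H.~Sohr, \emph{The Navier--Stokes Equations: An Elementary Functional Analytic Approach}, Birkh\"auser, 2001.
\bibitem[Squ33]{Sq} H.~B. Squire, \emph{On the stability for three-dimensional disturbances of viscous fluid flow between parallel walls}, Proc. Roy. Soc. London A 142 (1933), 621--628.
\bibitem[Tem95]{Te} R.~Temam, \emph{Navier--Stokes Equations and Nonlinear Functional Analysis}, 2nd ed., SIAM, 1995.
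\bibitem[Vuk04]{Vuk} J.~Vukadinovic, \emph{Density of global trajectories for filtered Navier--Stokes equations}, Nonlinearity 17 (2004), 953--974.
\end{thebibliography}
\end{document}
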